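\documentclass[a4paper,12pt]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\AS}{\mathcal{AS}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\diag}{diag}
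\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Periodicity of dislocation networks]{Periodicity of dislocation networks at semi-coherent interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\small{
We prove that the dislocations at a flat semi-coherent interface between three dimensional crystals form an exactly periodic square network. The crystals are linearly elastic and isotropic, with arbitrary moduli. The competitors are all systems of dislocation lines on the atomic grid of the interface, with arbitrary lattice Burgers vectors. If the core energy exceeds a threshold that is independent of the misfit, the square network of edge dislocations is the only minimizer, up to translations. Large bodies with free lateral boundary select the same pattern, and their surface energy density is explicit.

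For the vectorial Peierls--Nabarro model we obtain the same periodicity with no grid and no additional core energy, when the effective Poisson ratio is below $1-1/\sqrt2$. We show that it can fail above $1/3$.
}
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

When two crystals with slightly different lattice spacings are joined along a plane, the misfit is taken up by dislocations lying on the interface. On a cube face, the pattern commonly observed is a square network, made of two orthogonal families of straight and equally spaced edge dislocations. Since the work of van der Merwe \cite{vdM} and of Read and Shockley \cite{RS}, interface energies have been computed by assuming periodic patterns of this kind. In this paper we prove that the square network results from energy minimization in three dimensional linearized elasticity.

Fanzon, Palombaro and Ponsiglione \cite{FPP} set up the corresponding variational problem in finite elasticity. The ratio of the two spacings is $\alpha=1+\e$ with $\e=1/n$, and the unknown is an arbitrary system of dislocation lines on the atomic grid of the interface. Using the square network as a competitor, they showed that the minimal energy is asymptotically proportional to the area of the interface. They conjectured that optimal configurations become periodic as the interface grows \cite[Section 1.4]{FPP}.

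The question has since been answered for linearized models of \emph{two dimensional} crystals, where the interface is a line and dislocations are points. Uniform distribution was obtained in \cite{FPS} and exact periodicity in \cite{DPS}; see \cite{DGP,PS,CSa} for further developments. For two dimensional nonlinear models, the scaling $\e|\log\e|$ of the energy is proved in \cite{CSp}, following \cite{LL}.

In three dimensions the lines can bend, close up into loops and react with each other. The $\Gamma$-convergence results of \cite{CGM1,CGM2} identify the leading, logarithmic term of the energy of a planar network, and show that reactions can lower it. This term does not see the spacing of the lines. Indeed, the square network stores an energy of order $|\log\e|$ per unit length, while moving one of its lines by one atomic distance costs only an amount of order $\e^2$. The rigidity theorems of \cite{DG,GLL} concern a single dislocation, in a model that reduces to a scalar equation. To our knowledge, the periodicity of a network on a two dimensional interface has not been proved before.

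In the first part of the paper we consider the dislocation systems of \cite{FPP} between two isotropic half-spaces, the lower one being possibly rigid. The elastic moduli enter through a stiffness $\kappa$ and an effective Poisson ratio $\nu\in(-1,\frac12)$. Each dislocation is spread over one lattice spacing, and has a core energy $\gamma|\mathbf b|^2$ per unit length, where $\mathbf b$ is its Burgers vector. Our main result, Theorem \ref{thm:main}, states that
\begin{quote}
\emph{there is a universal constant $\gamma_0$ such that, if $\gamma>\gamma_0\kappa$, then for all elastic moduli, all misfits $\e=1/n$ and all periodic boxes of size $N\in n\N$, the minimizers are exactly the translates of the square network of spacing $n$.}
\end{quote}
The relative orientation of the crystals is part of the minimization, and the theorem comes with a stability estimate. It matters that $\gamma_0$ is independent of $n$. As $\e\to0$ the cores carry a vanishing fraction of the energy, so the elastic term is not a perturbation of the core term. For $\nu\le 1-1/\sqrt2$ one can take $\gamma_0=1/6$.

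In Theorem \ref{thm:free} we remove the periodic boundary conditions and return to the geometry of \cite{FPP}. We show that, as the size of the body tends to infinity, almost minimizers coincide locally with the square network, outside a vanishing fraction of the interface. This proves the conjecture of \cite{FPP} for the linearized model.

The difficulty lies in the elastic interaction between the two families of dislocations. Without it, the problem splits into one dimensional problems on the rows and columns of the interface, to which the convexity argument of Hubbard \cite{Hub} applies. A reduction to slices is also the strategy used to prove the optimality of stripes in \cite{GS,DR}. In our case the interaction has no sign, has the same homogeneity as the main term, and acts at all scales. We write it as a superposition of covariances of integer valued increments $p,q$ of the slip, and estimate each local covariance in two ways. The first estimate comes from the inequality $(p+q)(p+q-1)\ge0$ and is useful at short scales. The second expresses that $p$ and $q$ are almost independent where the lines are almost straight, and is useful at long scales. Neither is integrable over all scales, but their minimum is (Proposition \ref{prop:key}).

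In the last part of the paper we turn to the Peierls--Nabarro model, in which the slip is a continuous variable and the cores are produced by a periodic potential. Here there is no grid and no additional core energy. Theorem \ref{thm:PN} shows that the square network is the only minimizer for every misfit and every potential of the form $V(\phi_1)+V(\phi_2)$, provided $\nu<1-1/\sqrt2\approx0.293$. For two crystals with equal moduli, $\nu$ is their Poisson ratio. Some restriction is necessary, since for $\nu>1/3$ the statement can fail (Proposition \ref{prop:NM}). Both periodicity theorems also apply to the networks of screw dislocations at twist boundaries.

Like the exact results in \cite{DPS}, ours belong to linearized elasticity. We do not prove periodicity for the nonlinear energy of \cite{FPP}.

\section{A linearized line defect model}\label{sec:model}

\subsection{The elastic energy of an interface}
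We use the lattice spacing of the lower crystal as unit of length. Points are written $(x,x_3)$ with $x\in\R^2$, and the interface is $\{x_3=0\}$. The two half-spaces have energy densities
\[
W^\pm(\nabla u)=\mu^\pm\Big(|e(u)|^2+\frac{\nu^\pm}{1-2\nu^\pm}\,(\tr e(u))^2\Big),\qquad e(u):=\tfrac12(\nabla u+\nabla u^T),
\]
with $\mu^\pm>0$ and $-1<\nu^\pm<\frac12$. We allow $\mu^-=+\infty$, meaning that the underlayer is rigid and its displacement is zero.

\medskip
{\bf Notation.} A function on $\R^2$ is $N$-periodic if it has period $N$ in both variables. Its mean is $\av f$, and $\hat f(k):=\av{f e^{-ik\cdot x}}$ for $k\in\frac{2\pi}N\Z^2$. Sums over $k$ run over the nonzero points of this lattice. The rotation by $\pi/2$ is denoted by $J$. We let $\chi$ be the characteristic function of $(-\frac12,\frac12)$, $\Lambda:=\chi*\chi$, $\sinc t:=\frac{\sin t}t$ and $\sigma_i:=\sinc(k_i/2)$. Finally,
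\[
D_if:=f(\cdot+e_i)-f,\qquad \Delta^i_sf:=f(\cdot+\tfrac s2e_i)-f(\cdot-\tfrac s2e_i).
\]
In Sections \ref{sec:model} and \ref{sec:key}, $C$ and $c$ stand for positive universal constants.
\medskip

For an $N$-periodic $f\colon\R^2\to\R^2$, let $E^{el}(f)$ be the least elastic energy per unit interface area among $N$-periodic displacements $u^\pm$ with $u^+-u^-=(f,0)$ on the interface. The following formula is classical.

\begin{proposition}\label{prop:symbol}
We have
\begin{equation}\label{symbol}
E^{el}(f)=\frac12\sum_kK(k)\hat f(k)\cdot\overline{\hat f(k)},\qquad K(k):=\kappa|k|\Big(I-\nu\,\frac{Jk\otimes Jk}{|k|^2}\Big),
\end{equation}
where, setting $\varkappa^\pm:=3-4\nu^\pm$,
\[
\kappa=\Big(\frac1{\mu^+}+\frac{\varkappa^-}{\mu^-}\Big)^{-1}+\Big(\frac{\varkappa^+}{\mu^+}+\frac1{\mu^-}\Big)^{-1},\qquad \kappa(1-\nu)=\Big(\frac1{\mu^+}+\frac1{\mu^-}\Big)^{-1}.
\]
Moreover, $-1<\nu<\frac12$.
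\end{proposition}

\begin{proof}
By scaling and isotropy it suffices to consider the mode $k=e_1$. Let $g:=(i,0,-1)$. The decaying solution of the Lam\'e system in $\{x_3>0\}$ with trace $ae^{ix_1}$ is $\big(a+\frac{a\cdot g}{\varkappa^+}\,x_3\,g\big)e^{ix_1-x_3}$. Computing its traction, one finds that the Dirichlet-to-Neumann matrix has the orthogonal eigenvectors $e_2$, $g$, $\bar g$, with eigenvalues $\mu^+$, $2\mu^+$, $2\mu^+/\varkappa^+$. In the lower half-space the roles of $g$ and $\bar g$ are exchanged. When the jump is prescribed, the inverses of the eigenvalues add up. Since $e_1$ has equal weight on $g$ and $\bar g$, we obtain \eqref{symbol}. Finally, $1<\varkappa^\pm<7$ gives $\frac12\kappa(1-\nu)<\kappa<2\kappa(1-\nu)$.
\end{proof}

For equal moduli, $\nu=\nu^+$ and $\kappa=\frac{\mu^+}{2(1-\nu^+)}$. For a rigid underlayer,
\begin{equation}\label{rigid}
\nu=\frac1{4(1-\nu^+)},\qquad\kappa=\frac{4\mu^+(1-\nu^+)}{3-4\nu^+}.
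\end{equation}

\subsection{Description of the model}
Let $\e=\alpha-1=1/n$ with $n\in\N$. A \emph{slip} is a map $z\colon\Z^2\to\Z^2$, which we regard as a function on $\R^2$, constant on each cell $j+(-\frac12,\frac12)^2$. A side of a cell across which $z$ jumps is a dislocation segment, and the jump is its Burgers vector. Up to a shift of the origin, this is the class of dislocation systems considered in \cite{FPP}. Measured from the stress free states of the two crystals, the displacement jumps by $z-\e x$ across the interface.

A discontinuous datum has infinite energy in the linear theory. We therefore replace $z$ by $\tilde z:=z*(\chi\otimes\chi)$, the piecewise bilinear interpolation of its values on $\Z^2$. This is the two dimensional analogue of the affine cores used in \cite{FPS,DPS}.

Given $N\in n\N$, the admissible class $\AS_N$ consists of the slips $z$ such that
\[
w:=z-(\e I+\omega J)x\quad\text{ is $N$-periodic for some }\omega\in\R.
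\]
The term $\omega Jx$ in the jump is an infinitesimal rotation of the overlayer, and stores no energy. Writing $\tilde w:=w*(\chi\otimes\chi)$, we define the energy per unit area by
\begin{equation}\label{energy}
\E(z):=E^{el}(\tilde w)+\gamma\Av{|D_1z|^2+|D_2z|^2},
\end{equation}
where $\gamma>0$ is the core energy per unit length of an elementary dislocation. The \emph{square network} is the slip
\[
z^*(j):=\big(\lfloor j_1/n\rfloor,\lfloor j_2/n\rfloor\big),\qquad j\in\Z^2.
\]

We now introduce two measures of the distance of $z$ from $z^*$. For $t\in\R$ set
\[
\theta(t):=(t-\lfloor t\rfloor)(1-t+\lfloor t\rfloor),\qquad \xi_t(p):=(p-\lfloor t\rfloor)(p-\lfloor t\rfloor-1).
\]
Notice that $\xi_t\ge0$ on $\Z$. Since $\Delta_s^iz_i=\Delta^i_sw_i+\e s$ is integer valued with mean $\e s$,
\begin{equation}\label{defX}
X_i(s):=\Av{(\Delta_s^iw_i)^2}-\theta(\e s)=\Av{\xi_{\e s}(\Delta_s^iz_i)}\ge0.
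\end{equation}
The function $X_i$ is even, bounded and continuous, and vanishes identically for $z=z^*$. It is affine between consecutive integers, because this is true of both $\av{(\Delta_s^iz_i)^2}$ and $\theta(\e s)+\e^2s^2$. In particular, $X_i(s)=sX_i(1)$ on $[0,1]$. Moreover,
\begin{equation}\label{X1n}
X_i(1)=\Av{D_iz_i(D_iz_i-1)},\qquad X_i(n)=\Av{(z_i(\cdot+ne_i)-z_i-1)^2}.
\end{equation}
We set
\[
\X(z):=\sum_{i=1}^2\int_0^\infty\frac{X_i(s)}{\max\{1,s\}^2}\,ds,\qquad
\D(z):=X_1(1)+X_2(1)+\Av{(D_2z_1)^2+(D_1z_2)^2}.
\]
The first quantity detects uneven spacing. The second detects kinks and wrong Burgers vectors, and satisfies
\begin{equation}\label{core}
\Av{|D_1z|^2+|D_2z|^2}=2\e+\D(z).
\end{equation}

\begin{theorem}\label{thm:main}
There exist universal constants $\gamma_0,c>0$ such that, for all $\kappa>0$, $-1<\nu\le\frac12$, $n\in\N$, $N\in n\N$ and $z\in\AS_N$,
\begin{equation}\label{stab}
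\E(z)-\E(z^*)\ge c\,\kappa\,\X(z)+(\gamma-\gamma_0\kappa)\,\D(z).
\end{equation}
If $\gamma>\gamma_0\kappa$, the minimizers of $\E$ in $\AS_N$ are exactly the translates $z^*(\cdot+j)$, $j\in\Z^2$. For $\nu\le1-1/\sqrt2$ one can take $\gamma_0=1/6$.
\end{theorem}

The proof is completed in Subsection \ref{sub:proof}.

\subsection{Decomposition of the energy}
We first separate the one dimensional part of the symbol. Set $\tau:=0$ if $\nu\le1-1/\sqrt2$, and $\tau:=\nu$ otherwise, so that $0\le\tau\le\frac12$.

\begin{proposition}\label{prop:matrix}
For every $k\neq0$ we have, in the sense of Hermitian forms,
\begin{equation}\label{matrix}
K(k)\ge\kappa\begin{pmatrix}|k_1|&\tau k_1k_2/|k|\\ \tau k_1k_2/|k|&|k_2|\end{pmatrix}.
\end{equation}
If $\nu<1-1/\sqrt2$ and $k_1k_2\ne0$, the inequality is strict.
\end{proposition}

\begin{proof}
Let $|k|=1$ and $c_i:=|k_i|$. The matrix $\kappa^{-1}K(k)-\diag(c_1,c_2)$ has off-diagonal entries $\nu k_1k_2$ and diagonal entries $(1-c_i)(1-\nu(1+c_i))$. The latter are nonnegative since $\nu\le\frac12$, which settles the case $\tau=\nu$. Using $k_1^2k_2^2=(1-c_1^2)(1-c_2^2)$, the determinant of this matrix equals
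\[
(1-c_1)(1-c_2)\big(1-\nu(2+c_1+c_2)\big).
\]
The remaining claims follow from $c_1+c_2\le\sqrt2$ and $(2+\sqrt2)^{-1}=1-1/\sqrt2$.
\end{proof}

To express the off-diagonal term in real space, we introduce the positive kernel
\[
m(s,t):=\partial_s\partial_t\frac1{\sqrt{s^2+t^2}}=\frac{3st}{(s^2+t^2)^{5/2}},\qquad s,t>0,
\]
which is symmetric, homogeneous of degree $-3$, and satisfies
\begin{equation}\label{marginal}
\int_0^\infty m(s,t)\,dt=\frac1{s^2}.
\end{equation}
Taking the Fourier transform of $|x|^{-1}=\int_{|x_1|}^\infty\int_{|x_2|}^\infty m(s,t)\,dt\,ds$ gives
\begin{equation}\label{repr}
\frac{k_1k_2}{|k|}=\frac4\pi\int_0^\infty\!\!\int_0^\infty m(s,t)\sin\frac{k_1s}2\,\sin\frac{k_2t}2\,ds\,dt.
\end{equation}
The interaction between the two families of dislocations is defined by
\[
\CC(z):=\int_1^\infty\!\!\int_1^\infty m(s,t)\Av{\Delta_s^1w_1\,\Delta_t^2w_2}\,ds\,dt.
\]

\begin{proposition}\label{prop:dec}
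For every $z\in\AS_N$,
\[
\E(z)-\E(z^*)\ge\frac\kappa{2\pi}\big(\X(z)+2\tau\,\CC(z)\big)+\Big(\gamma-\frac\kappa6-C\tau\kappa\Big)\D(z).
\]
\end{proposition}

\begin{proof}
The Fourier coefficients of $\tilde w$ are $\sigma_1\sigma_2\hat w$. By \eqref{matrix},
\begin{equation}\label{dec1}
E^{el}(\tilde w)\ge\frac\kappa2(I_1+I_2)+\kappa\tau I_{12},
\end{equation}
where
\[
I_i:=\sum_k|k_i|\sigma_1^2\sigma_2^2|\hat w_i|^2,\qquad I_{12}:=\sum_k\frac{k_1k_2}{|k|}\sigma_1^2\sigma_2^2\re\big(\hat w_1\overline{\hat w_2}\big).
\]
For $z=z^*$ the function $w_i$ depends only on $x_i$. Hence \eqref{dec1} is then an equality, with $I_{12}=0$ and $I_i=I_i^*:=\sum_k|k_i|\sigma_i^2|\hat w_i^*|^2$.

Let us estimate $I_1$. We have $|k_1|\sigma_1^2\le2$ and $1-\sigma_2^2=\frac12\int\Lambda(t)|e^{ik_2t}-1|^2dt$. Therefore
\begin{equation}\label{dec2}
\sum_k|k_1|\sigma_1^2(1-\sigma_2^2)|\hat w_1|^2\le\int\Lambda(t)\Av{(\Delta^2_tz_1)^2}\,dt=\frac13\Av{(D_2z_1)^2},
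\end{equation}
where we used that $\av{(\Delta^2_tz_1)^2}=|t|\av{(D_2z_1)^2}$ for $|t|\le1$. Next, consider
\[
G(s):=-\log|1-s^{-2}|=2\log|s|-\log|s-1|-\log|s+1|.
\]
This function is integrable on $\R$, and its Fourier transform is $-2\pi(1-\cos k)/|k|$. It follows that $|k_1|\sigma_1^2=\frac2\pi\int_0^\infty(1-\cos k_1s)G(s)\,ds$, and hence
\[
\sum_k|k_1|\sigma_1^2|\hat w_1|^2=\frac1\pi\int_0^\infty\Av{(\Delta_s^1w_1)^2}G(s)\,ds=I_1^*+\frac1\pi\int_0^\infty X_1(s)G(s)\,ds.
\]
Now $X_1$ is linear on $[0,1]$, $\int_0^1sG(s)\,ds=0$, and $G(s)\ge s^{-2}$ for $s>1$. Together with \eqref{dec2} and the analogous estimates for $I_2$, this gives
\begin{equation}\label{dec3}
\begin{aligned}
\sum_i(I_i-I_i^*)&\ge\frac1\pi\Big(\X(z)-\frac{X_1(1)+X_2(1)}2\Big)-\frac13\Av{(D_2z_1)^2+(D_1z_2)^2}\\
&\ge\frac1\pi\X(z)-\frac13\D(z).
\end{aligned}
\end{equation}

We pass to $I_{12}$. By Parseval's identity and \eqref{repr},
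\[
I_{12}-\frac1\pi\CC(z)=\sum_{k_1k_2\ne0}\eta(k)\re\big(k_2\hat w_1\,\overline{k_1\hat w_2}\big),
\]
where
\[
\eta(k):=\frac{\sigma_1^2\sigma_2^2-1}{|k|}+\frac4\pi\iint_{\min\{s,t\}<1}m(s,t)\,\frac{\sin(k_1s/2)}{k_1}\,\frac{\sin(k_2t/2)}{k_2}\,ds\,dt.
\]
The first term is bounded by $C\min\{|k|,|k|^{-1}\}$. For the second we use
\[
\Big|\frac{\sin(k_1s/2)}{k_1}\Big|\le C\,\frac{s+s^{3/4}}{(1+|k_1|)^{1/4}},
\]
and observe that $m(s,t)(s+s^{3/4})(t+t^{3/4})$ is integrable on $\{\min\{s,t\}<1\}$. Thus
\[
|\eta(k)|\le C(1+|k_1|)^{-1/4}(1+|k_2|)^{-1/4}.
\]
The measure $\partial_2z_1$ has constant density $D_2z_1(j)$ on the upper side of the cell centered at $j$. Therefore $|k_2\hat w_1(k)|=|\sigma_1\beta_1(k)|$, where $\beta_1$ is the discrete Fourier transform of $D_2z_1$. The function $\beta_1$ is $2\pi$-periodic, and the sum of $|\beta_1|^2$ over one period is $\av{(D_2z_1)^2}$. In the same way, $|k_1\hat w_2(k)|=|\sigma_2\beta_2(k)|$, with $\beta_2$ the transform of $D_1z_2$. Since $|\eta\sigma_1\sigma_2|\le C\prod_i(1+|k_i|)^{-5/4}$, its sum over each coset of $2\pi\Z^2$ is at most $C$. The Cauchy--Schwarz inequality yields
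\begin{equation}\label{dec4}
\Big|I_{12}-\frac1\pi\CC(z)\Big|\le C\D(z).
\end{equation}
The claim follows from \eqref{core}, \eqref{dec1}, \eqref{dec3} and \eqref{dec4}.
\end{proof}

\section{The interaction between the two families of dislocations}\label{sec:key}

The aim of this section is the following estimate, which is uniform in $n$ and $N$.

\begin{proposition}\label{prop:key}
There exist universal constants $\lambda\in(0,1)$ and $C$ such that
\[
\CC(z)\ge-\lambda\,\X(z)-C\,\D(z)\qquad\text{for every }z\in\AS_N.
\]
\end{proposition}

\subsection{Rescaling and local averages}
Until the proof of Proposition \ref{prop:key} is complete, we use the spacing of the network as unit of length. That is, we write $z$, $w$ and $X_i$ for $z(n\,\cdot)$, $w(n\,\cdot)$ and $X_i(n\,\cdot)$. For $s,t>0$ set
\[
p_s:=\Delta_s^1z_1,\qquad q_t:=\Delta_t^2z_2,\qquad P_s:=p_s-s=\Delta^1_sw_1,\qquad Q_t:=q_t-t=\Delta^2_tw_2.
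\]
Then $X_1(s)=\av{\xi_s(p_s)}$ and $X_2(t)=\av{\xi_t(q_t)}$. Define
\[
\X':=\sum_i\int_0^\infty\frac{X_i(s)}{\max\{\e,s\}^2}\,ds,\qquad\CC':=\int_\e^\infty\!\!\int_\e^\infty m(s,t)\av{P_sQ_t}\,ds\,dt.
\]
Let $L$ be the mass per unit area of the periodic measure
\[
\Sigma:=|\partial_2z_1|+|\partial_1z_2|+(\partial_1z_1)^-+(\partial_2z_2)^-.
\]
A change of variables gives $\X=\e\X'$ and $\CC=\e\,\CC'$. Also $\e L\le\D$, because $|p|\le p^2$ and $p^-\le p(p-1)$ on $\Z$. It is therefore enough to prove that
\begin{equation}\label{goal}
-\CC'\le\lambda\X'+CL.
\end{equation}

Given $R\ge1$, let $\rho:=R^{-1}\chi(\cdot/R)*\chi$. This is an even probability density, supported in $[-R,R]$, with $\rho\le1$ and $|\rho'|\le1$. For $y\in\R^2$ we denote by $\EE$, $\Var$ and $\Cov$ the expectation, variance and covariance with respect to the product measure
\[
\rho(x_1-y_1)\rho(x_2-y_2)\,dx.
\]
They are periodic functions of $y$, and $\av{\EE f}=\av f$. In particular,
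\begin{equation}\label{split}
\av{P_sQ_t}=\Av{\EE P_s\;\EE Q_t}+\Av{\Cov(p_s,q_t)}.
\end{equation}
We treat the two terms in turn.

\subsection{The long wavelengths}
Let $w_i^\circ$ be the convolution of $w_i$ with $\chi$ in the variable $x_i$. For the square network this function is constant.

\begin{lemma}\label{lem:low}
The following properties hold.
\begin{itemize}
\item[i)] $\av{(\Delta_s^iw_i^\circ)^2}\le\int\Lambda(u)X_i(s+u)\,du$ for every $s\in\R$.
\item[ii)] For every $\delta>0$ there exists $R\ge1$, depending only on $\delta$, such that
\[
\int_0^\infty\Av{(\EE P_s)^2+(\EE Q_s)^2}\,\frac{ds}{s^2}\le(1+\delta)\X'.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $i=1$. For fixed $x$, the function $u\mapsto w_1(x+ue_1)+u$ is constant modulo $\Z$. Hence the variance of $u\mapsto w_1(x+ue_1)$ on an interval of length one is at least $\int_0^1\dist^2(u,\Z)\,du=\frac1{12}$. It follows that
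\[
\iint\chi(u)\chi(u')\Big(w_1\big(x+(u+\tfrac s2)e_1\big)-w_1\big(x+(u'-\tfrac s2)e_1\big)\Big)^2du\,du'\ge\big(\Delta_s^1w_1^\circ(x)\big)^2+\frac16.
\]
The mean in $x$ of the left hand side is $\int\Lambda(u)(X_1+\theta)(s+u)\,du$. Since $\theta$ is $1$-periodic with mean $\frac16$, we have $\int\Lambda(u)\theta(s+u)\,du=\frac16$. This proves i).

For $|u|\le1$ we have $1+|s|\ge\max\{\e,|s+u|\}$. Integrating i) against $\frac12(1+|s|)^{-2}$ over $\R$, we obtain
\[
\sum_kg(k_1)|\hat w_1^\circ|^2\le\int_0^\infty\frac{X_1(s)}{\max\{\e,s\}^2}\,ds,\qquad g(a):=\int_0^\infty\frac{4\sin^2(as/2)}{(1+s)^2}\,ds.
\]
On the other hand,
\[
\int_0^\infty\Av{(\EE P_s)^2}\frac{ds}{s^2}\le\sum_k\pi|k_1|\sinc^2(Rk_1/2)\,|\hat w_1^\circ|^2.
\]
The function $g$ is continuous, positive for $a\ne0$, and tends to $2$ at infinity. Moreover, $g(a)/|a|\to\pi$ as $a\to0$. Choose $a_0>0$ such that $\pi|a|\le(1+\delta)g(a)$ for $|a|\le a_0$. For $|a|\ge a_0$ we have $\pi|a|\sinc^2(Ra/2)\le4\pi/(R^2a_0)$, and this is smaller than $g(a)$ if $R$ is large. The same argument applies to $Q_s$, and ii) follows.
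\end{proof}

Let $c_*:=\int_0^\infty m(1,u)\sqrt u\,du$. Since $\int_0^\infty m(1,u)\,du=\int_0^\infty m(1,u)\,u\,du=1$, the Cauchy--Schwarz inequality gives $c_*<1$. We fix once and for all $\delta>0$ such that
\begin{equation}\label{delta}
c_*(1+\delta)+\delta<1,
\end{equation}
and the corresponding $R$ from Lemma \ref{lem:low}. Both are universal constants. We have
\[
-2\,\EE P_s\,\EE Q_t\le\sqrt{t/s}\,(\EE P_s)^2+\sqrt{s/t}\,(\EE Q_t)^2,\qquad\int_0^\infty m(s,t)\sqrt{t/s}\,dt=\frac{c_*}{s^2},
\]
and therefore
\begin{equation}\label{means}
-2\int_\e^\infty\!\!\int_\e^\infty m(s,t)\Av{\EE P_s\;\EE Q_t}\,ds\,dt\le c_*(1+\delta)\X'.
\end{equation}

Next we bound the local density of dislocations. Set
\[
T(y):=\big(|\partial_1z_1|+|\partial_2z_2|\big)\big(y+(-2R,2R)^2\big),\qquad\ell(y):=\Sigma\big(y+(-4R,4R)^2\big),
\]
so that $\av\ell=64R^2L$.

\begin{lemma}\label{lem:T}
For every $M\ge144R^2$ we have $\av{T\,\mathbf 1_{\{T>M\}}}\le CL+C\X'/M$.
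\end{lemma}

\begin{proof}
Let $\zeta:=\mathbf 1_{(-3R,3R)}*\chi$. This function equals $1$ on $(-2R,2R)$ and is supported in $(-4R,4R)$. Since $\partial_1z_1=1+\partial_1w_1$, an integration by parts gives
\[
\int\zeta(x_1-y_1)\zeta(x_2-y_2)\,d\,\partial_1z_1=36R^2+\int\zeta(x_2-y_2)\,\Delta^1_{6R}w_1^\circ(y_1,x_2)\,dx_2.
\]
By Lemma \ref{lem:low} i), the mean square in $y$ of the last integral is at most $C\X'$. We use $|\partial_1z_1|=\partial_1z_1+2(\partial_1z_1)^-$, and argue in the same way for $z_2$. This gives
\[
T\le72R^2+2\ell+Y,\qquad\text{with }Y\ge0,\quad\av{Y^2}\le C\X'.
\]
Where $T>M$, we deduce that $T\le4\ell+2Y$. Hence either $T\le8\ell$, or $T\le4Y$. In the second case, $T\le T^2/M\le16Y^2/M$.
\end{proof}

\subsection{The local covariances}
The part of the covariance that is not controlled by $X_1$ and $X_2$ is
\[
\Psi_{s,t}(y):=\Big(-2\Cov(p_s,q_t)-\EE\,\xi_s(p_s)-\EE\,\xi_t(q_t)\Big)^+.
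\]

\begin{lemma}\label{lem:cov}
We have $\displaystyle\int_0^\infty\!\!\int_0^\infty m(s,t)\av{\Psi_{s,t}}\,ds\,dt\le\delta\X'+CL$.
\end{lemma}

\begin{proof}
We write $p,q,\Psi$ for $p_s,q_t,\Psi_{s,t}$.

\emph{Step 1: bounds from integrality.} Since $\xi_s(p)+\frac14=(p-\lfloor s\rfloor-\frac12)^2$,
\begin{equation}\label{var}
\Var p\le\EE\,\xi_s(p)+\tfrac14,\qquad\Var q\le\EE\,\xi_t(q)+\tfrac14.
\end{equation}
As $-2\Cov(p,q)\le\Var p+\Var q$, we get
\begin{equation}\label{half}
\Psi\le\tfrac12\qquad\text{for all }s,t>0.
\end{equation}
If $s,t<1$, then $\EE|p|\le sT$ and $\EE|q|\le tT$. Moreover, since $p+q$ is an integer,
\[
\xi_s(p)+\xi_t(q)+2pq=(p+q)(p+q-1)\ge0.
\]
Taking expectations, we obtain
\begin{equation}\label{small1}
\Psi\le2\,|\EE p|\,|\EE q|\le2st\,T^2\qquad\text{for }s,t<1.
\end{equation}

\emph{Step 2: bounds from independence.} Let $\EE_i$ be the partial expectation in the variable $x_i$. Since the measure is a product, we have the Hoeffding-type decomposition
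\begin{equation}\label{anova}
\Cov(p,q)=\EE\big[(p-\EE_2p)(q-\EE_1q)\big]+\Cov(\EE_1p,\EE_1q)+\Cov(\EE_2p,\EE_2q).
\end{equation}
Below, $\osc_i$ denotes the essential oscillation in $x_i$ over the interval $|x_i-y_i|\le R$. The function $\osc_2p$ depends only on $x_1$, while $\osc_1q$ depends only on $x_2$. Hence the first term in \eqref{anova} is bounded in modulus by $\EE_1[\osc_2p]\,\EE_2[\osc_1q]$. The second term equals $\EE[(\EE_1p-\EE p)(q-\EE q)]$, and similarly for the third. Therefore
\begin{equation}\label{covbound}
|\Cov(p,q)|\le\EE_1[\osc_2p]\,\EE_2[\osc_1q]+\osc_2(\EE_1p)\,\EE|q-\EE q|+\osc_1(\EE_2q)\,\EE|p-\EE p|.
\end{equation}
Let $v(x_1)$ be the variation of $z_1(x_1,\cdot)$ on $(y_2-2R,y_2+2R)$. The integral of $v$ over an interval is the mass of $|\partial_2z_1|$ in the corresponding rectangle, and $\osc_2p\le v(x_1+\frac s2)+v(x_1-\frac s2)$. Since $\rho\le1$,
\[
\osc_2(\EE_1p)\le\EE_1[\osc_2p]\le a_1:=\ell(y+\tfrac s2e_1)+\ell(y-\tfrac s2e_1).
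\]
In the same way,
\[
\osc_1(\EE_2q)\le\EE_2[\osc_1q]\le a_2:=\ell(y+\tfrac t2e_2)+\ell(y-\tfrac t2e_2).
\]

If $s<1$, then $\EE_1[\osc_2p]\le2\ell(y)$. Moreover,
\[
\EE_1p=\int\big(\rho(x_1-y_1-\tfrac s2)-\rho(x_1-y_1+\tfrac s2)\big)z_1(x_1,x_2)\,dx_1,
\]
so that $|\rho'|\le1$ yields the better estimate $\osc_2(\EE_1p)\le s\,\ell(y)$. The same holds for $q$. Using $\EE|p-\EE p|\le2sT$ and $\EE|q-\EE q|\le2tT$ in \eqref{covbound}, we find
\begin{equation}\label{small2}
\Psi\le2|\Cov(p,q)|\le8\ell^2+8st\,\ell\,T\qquad\text{for }s,t<1.
\end{equation}

\emph{Step 3: the region $\max\{s,t\}\ge1$.} By \eqref{var},
\[
2a_1\EE|q-\EE q|\le2a_1\sqrt{\Var q}\le a_1+a_1^2+\EE\,\xi_t(q),
\]
and likewise with the roles of $p$ and $q$ exchanged. Thus \eqref{covbound} gives $\Psi\le(a_1+a_2)+(a_1+a_2)^2$. In view of \eqref{half}, $\Psi\le2(a_1+a_2)$, and so $\av\Psi\le CL$. By \eqref{marginal}, the integral of $m$ over this region is at most $2$. Its contribution is therefore at most $CL$.

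\emph{Step 4: the region $s,t<1$.} The functions $m(s,t)\min\{1,st\}$ and $m(s,t)\,st$ are integrable on $(0,\infty)^2$ and on $(0,1)^2$, respectively. By homogeneity,
\[
\int_0^\infty\!\!\int_0^\infty m(s,t)\min\{a^2,st\,T^2\}\,ds\,dt=C\,a\,T\qquad\text{for every }a\ge0.
\]
From \eqref{half} and \eqref{small1} we have $\Psi\le2\min\{1,stT^2\}$. From \eqref{small1} and \eqref{small2} we have $\Psi\le8\min\{\ell^2,stT^2\}+8st\,\ell\,T$. Hence, for every $y$ and every $M>0$,
\[
\int_0^1\!\!\int_0^1m(s,t)\Psi_{s,t}\,ds\,dt\le C\min\{1,\ell\}\,T\le CM\ell+C\,T\,\mathbf 1_{\{T>M\}}.
\]
We take the mean in $y$ and apply Lemma \ref{lem:T}, with $M$ a universal constant so large that the coefficient of $\X'$ is at most $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By the definition of $\Psi$,
\[
-2\Av{\Cov(p_s,q_t)}\le X_1(s)+X_2(t)+\av{\Psi_{s,t}}.
\]
By \eqref{marginal}, the integral of $m(s,t)(X_1(s)+X_2(t))$ over $(\e,\infty)^2$ is at most $\X'$. Combining \eqref{split}, \eqref{means} and Lemma \ref{lem:cov}, we obtain
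\[
-2\,\CC'\le\big(1+c_*(1+\delta)+\delta\big)\X'+CL.
\]
By \eqref{delta}, this is \eqref{goal} with $\lambda<1$.
\end{proof}

\subsection{Optimality of the square network}\label{sub:proof}
We go back to the original unit of length.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $0\le2\tau\le1$, Proposition \ref{prop:key} gives
\[
\X+2\tau\,\CC\ge(1-\lambda)\X-C\tau\D.
\]
Inserting this in Proposition \ref{prop:dec} proves \eqref{stab}, with $\gamma_0=1/6$ when $\tau=0$.

Let $\gamma>\gamma_0\kappa$. Then $z^*$ and its translates are minimizers, and every minimizer satisfies $\X=\D=0$. Since $X_i$ is continuous, it vanishes identically. By \eqref{X1n} and the definition of $\D$, at every $j\in\Z^2$ we have
\begin{equation}\label{regular}
D_2z_1(j)=D_1z_2(j)=0,\qquad D_iz_i(j)\in\{0,1\},\qquad z_i(j+ne_i)=z_i(j)+1.
\end{equation}
Thus $z_i$ depends only on $j_i$, and its increments are the characteristic function of a residue class modulo $n$. This means that $z$ is a translate of $z^*$.
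\end{proof}

As a consequence we obtain a formula of van der Merwe type, with no assumption on the geometry of the dislocations.

\begin{corollary}\label{cor:vdM}
If $\gamma>\gamma_0\kappa$, the minimum of $\E$ in $\AS_N$ is independent of $N$ and equals
\[
E_\alpha:=\frac{\kappa}{\pi^3\e}\sum_{l=1}^\infty\frac{\sin^2(\pi l\e)}{l^3}+2\gamma\e
=\frac{\kappa\e}\pi\Big(\log\frac1{2\pi\e}+\frac32\Big)+2\gamma\e+O(\kappa\e^3).
\]
\end{corollary}

\begin{proof}
The nonconstant modes of $w_i^*$ have frequencies $2\pi l\e\,e_i$ and moduli $(2\pi|l|)^{-1}$, with $l\in\Z\setminus\{0\}$. This gives the first expression. The expansion follows by integrating twice the identity $\frac{d^2}{dt^2}\sum_ll^{-3}\sin^2(lt)=-2\log(2\sin t)$, valid on $(0,\pi)$.
\end{proof}

For a rigid underlayer, \eqref{rigid} shows that the energy per unit dislocation length is
\[
\frac{2\mu^+(1-\nu^+)}{\pi(3-4\nu^+)}\log\frac1\e+\gamma+O(1).
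\]
This has the form predicted in \cite[Section 1.4]{FPP}. The prefactor $\frac{\mu^+}{2\pi(1-\nu^+)}$ suggested there agrees with ours only in the incompressible limit.

\begin{remark}[Twist boundaries]\label{rem:twist}
At a twist boundary of angle $\e$, the slips are such that $z-\e Jx$ is periodic. The substitution $z=Jz'$ preserves the core energy. It turns $K$ into $J^TKJ$, which is again of the form \eqref{symbol}, with parameters
\[
\kappa'=\kappa(1-\nu),\qquad\nu'=-\frac\nu{1-\nu}\in\Big(-1,\frac12\Big).
\]
Hence, for $\gamma>\gamma_0\kappa'$, the square network of screw dislocations $Jz^*$ is the only minimizer, up to translations. If $\nu\ge0$, then $\gamma>\kappa'/6$ is enough.
\end{remark}

\begin{remark}[Anisotropy]\label{rem:aniso}
The proof of Theorem \ref{thm:main} uses only two properties of the symbol: the identities $K_{ii}(te_i)=\kappa|t|$, and inequality \eqref{matrix} for some $\tau\in[0,\frac12]$. The theorem therefore holds for every anisotropic symbol with these properties.
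\end{remark}

\section{Large interfaces with free lateral boundary}\label{sec:free}

In this section the underlayer is rigid, and $\kappa,\nu$ are given by \eqref{rigid}. As in \cite{FPP}, we fix $h>0$ and consider an overlayer $\Omega_r^+:=S_r\times(0,hr)$, where $S_r:=(0,r)^2$ and $r\in\N$. A pair $(z,u)$ is admissible if $z\colon\{0,\dots,r\}^2\to\Z^2$, $u\in H^1(\Omega_r^+;\R^3)$, and $u=(\tilde z-\e x,0)$ on $S_r$. No condition is imposed on the rest of the boundary. We set
\[
E_r(z,u):=\int_{\Omega_r^+}W^+(\nabla u)+\gamma\sum_{j\in\{0,\dots,r-1\}^2}\big(|D_1z(j)|^2+|D_2z(j)|^2\big),
\]
and denote by $E_{\alpha,r}$ the infimum of $E_r$ over admissible pairs. Constants may now depend on $n$, $h$, $\gamma$ and the elastic moduli.

\begin{theorem}\label{thm:free}
Let $\gamma>\gamma_0\kappa$. Then the following properties hold.
\begin{itemize}
\item[i)] $E_{\alpha,r}/r^2\to E_\alpha$ as $r\to+\infty$, with $E_\alpha$ as in Corollary \ref{cor:vdM}.
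\item[ii)] Let $(z_r,u_r)$ be admissible pairs with $E_r(z_r,u_r)=E_{\alpha,r}+o(r^2)$, and let $l\in\N$. For all but $o(r^2)$ of the sites $j\in\Z^2\cap S_r$, the slip $z_r$ coincides on $j+\{0,\dots,l\}^2$ with a translate of $z^*$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the far field energy is negligible.} Restricting the periodic minimizer to $\Omega_r^+$ gives $E_{\alpha,r}\le E_\alpha r^2+O(r)$. As in \cite{FPP}, by packing translates of $\Omega_{r'}^+$ into $\Omega_r^+$ we find, for $r'\le r$ and every admissible pair,
\[
E_r(z,u)\ge\lfloor r/r'\rfloor^2E_{\alpha,r'}+\int_{\Omega_r^+\cap\{x_3>hr'\}}W^+(\nabla u).
\]
Hence $E_{\alpha,r}/r^2$ converges to its supremum $\bar E$, and $\bar E\le E_\alpha$. Let $(z,u)=(z_r,u_r)$ be as in ii). Letting first $r\to+\infty$ and then $r'\to+\infty$, we see that
\begin{equation}\label{far}
\int_{\Omega_r^+\cap\{x_3>tr\}}|e(u)|^2=o(r^2)\qquad\text{for every }t>0.
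\end{equation}

\emph{Step 2: removal of a rigid motion.} Define $U_r:=r^{-1/2}u(r\,\cdot)$ on $\Omega_1^+$, and let $\Pi_r$ be its $L^2$ projection on the infinitesimal rigid motions. By Korn's inequality, $U_r-\Pi_r$ is bounded in $H^1$. By \eqref{far}, each weak limit is an infinitesimal rigid motion, and hence is zero. Thus $U_r-\Pi_r\to0$ in $L^2(\Omega_1^+)$ and in $L^2(S_1)$. The third component of $U_r$ vanishes on $S_1$, so the third component of $\Pi_r$ tends to zero. Scaling back, we find $\omega\in\R$ and $d\in\R^2$, depending on $r$, such that $v:=u-(\omega Jx+d,0)$ satisfies
\begin{equation}\label{vsmall}
\int_{\Omega_r^+}|v|^2=o(r^4),\qquad\int_{S_r}|v|^2=o(r^3).
\end{equation}
Let $N:=n\lceil r/n\rceil$. Changing $\omega$ by at most $1/N$ does not affect \eqref{vsmall}, so we may assume that $N\omega\in\Z$. Set $A:=\e I+\omega J$ and $f(j):=z(j)-Aj-d$, extended by zero outside $\overline{S_r}$. Then $v=(\tilde f,0)$ on $S_r$, and \eqref{vsmall} gives
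\begin{equation}\label{fsmall}
\sum_j|f(j)|^2=o(r^3).
\end{equation}
Moreover, $|A|\le C$. To see this, average over $j$ the increments of $z=Aj+d+f$ from $j$ to $j+\lfloor r/2\rfloor e_1$, and use \eqref{fsmall} and the bound on the core energy.

\emph{Step 3: a periodic competitor.} Fix a small $\delta>0$. In what follows $C$ is independent of $\delta$, and the terms $o(\cdot)$ refer to $r\to+\infty$ with $\delta$ fixed. Let $\zeta\colon\R^2\to[0,1]$ be a smooth function with $|\nabla\zeta|\le C/(\delta r)$, supported in $[\delta r,r-\delta r]^2$ and equal to $1$ on $[2\delta r,r-2\delta r]^2$. Taking integer parts componentwise, define
\[
z'(j):=\lfloor Aj+d+\zeta(j)f(j)\rfloor,\qquad j\in\{0,\dots,N\}^2.
\]
Since $NA$ has integer entries, $z'$ extends to an element of $\AS_N$. It coincides with $z$ where $\zeta=1$.

The function $g:=\tilde z'-Ax-d-\zeta\tilde f$ on $S_N$ has a Lipschitz $N$-periodic extension. It vanishes on each unit square with integer vertices where $\zeta\equiv1$. On each of the remaining squares, whose number is at most $C\delta r^2$ for large $r$, we have
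\[
|g|+|\nabla g|\le C+\frac C{\delta r}\max|f|,
\]
the maximum being taken over the vertices. By \eqref{fsmall}, $\|g\|^2_{H^1(S_N)}\le C\delta r^2+o(r^2)$. The displacement
\[
u':=\zeta(x)\Big(1-\frac{x_3}{hr}\Big)^+v+(1-x_3)^+(g,0)
\]
extends $N$-periodically to the upper half-space, and has trace $(\tilde z'-Ax-d,0)$. Since $e(v)=e(u)$ and the cut-off takes values in $[0,1]$, the triangle inequality and \eqref{vsmall} give
\[
\Big(\int_{S_N\times(0,\infty)}W^+(\nabla u')\Big)^{1/2}\le\Big(\int_{\Omega_r^+}W^+(\nabla u)\Big)^{1/2}+C\sqrt\delta\,r+o(r).
\]
Similarly, $D_iz'-\zeta D_iz$ vanishes where $\zeta(j)=\zeta(j+e_i)=1$, and is bounded by $C+C|f(j+e_i)|/(\delta r)$ elsewhere. Hence the square root of the core energy also increases by at most $C\sqrt\delta\,r+o(r)$. Altogether,
\[
\E(z')\le\bar E+C\sqrt\delta+o(1).
\]

\emph{Step 4: conclusion.} By Theorem \ref{thm:main}, $\E(z')\ge E_\alpha$. As $\delta$ is arbitrary, $\bar E=E_\alpha$, which is i). Then \eqref{stab} gives $\X(z')+\D(z')\le C\sqrt\delta+o(1)$. Since $X_i$ is nonnegative and affine on $[n,n+1]$, we have $X_i(n)\le2(n+1)^2\X$. By \eqref{X1n}, the fraction of the sites at which $z'$ violates \eqref{regular} is at most $C\sqrt\delta+o(1)$. The same is true of $z$, which differs from $z'$ only on a fraction $C\delta$ of the sites. Letting $\delta\to0$, we conclude that $z$ violates \eqref{regular} at $o(r^2)$ sites.

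Finally, we may assume $l\ge n$. If \eqref{regular} holds at all the sites of a square of side $l$, then $z$ coincides on it with a translate of $z^*$. This proves ii).
\end{proof}

\section{The Peierls--Nabarro model}\label{sec:PN}

\subsection{The energy functional}
We now let the slip vary continuously, as in \cite{vdM,KO}. Let $V\colon\R\to\R$ be continuous, $1$-periodic and not constant. Let $\e>0$ be any real number, and let $N\in\e^{-1}\N$. The admissible slips are the maps $\phi\colon\R^2\to\R^2$ such that $w:=\phi-(\e I+\omega J)x$ is $N$-periodic and locally in $H^{1/2}$, for some $\omega\in N^{-1}\Z$. Their energy is
\[
E^{PN}(\phi):=E^{el}(w)+\Av{V(\phi_1)+V(\phi_2)}.
\]
The corresponding one dimensional functional acts on functions $U(t)=\e t+f(t)$, with $f$ of period $N$, and is given by
\[
F(U):=\frac\kappa2\sum_k|k||\hat f(k)|^2+\av{V(U)}=\frac\kappa{2\pi}\int_0^\infty\frac{\av{(f(\cdot+s)-f)^2}}{s^2}\,ds+\av{V(U)}.
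\]
The next lemma rests on the comparison argument of Aubry--Mather theory \cite{AL}.

\begin{lemma}\label{lem:1d}
The functional $F$ has a minimizer $U^*$, which is unique up to translations of the variable. It is not affine, it satisfies $U^*(t+\e^{-1})=U^*(t)+1$, and it does not depend on $N$.
\end{lemma}

\begin{proof}
Translating $U$ by $a$ preserves $F$ and adds $\e a$ to $\av f$. Hence we can fix the mean of $f$, and the direct method provides a minimizer. Let $U,U'$ be two minimizers such that $d:=U-U'$ has zero mean. Then
\[
F(\max\{U,U'\})+F(\min\{U,U'\})=F(U)+F(U')-\frac\kappa\pi\int_\R\frac{\av{d^+\,d^-(\cdot+s)}}{s^2}\,ds.
\]
By minimality the integral vanishes. Thus $d$ has a sign, and so $d=0$. This proves uniqueness up to translations. Taking $U'=U(\cdot+\e^{-1})-1$ proves the periodicity, and with it the independence of $N$.

Finally, choose a smooth $1$-periodic $\varphi$ with $\int_0^1V\varphi'>0$. A change of variables gives
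\[
F\big(\e t+a\varphi(\e t)\big)=\int_0^1V-a\int_0^1V\varphi'+O(a^2)\qquad\text{as }a\to0.
\]
For small $a>0$ this is less than $\int_0^1V$, which is the energy of the affine competitors.
\end{proof}

\subsection{Periodicity of minimizers}

\begin{theorem}\label{thm:PN}
Let $\nu<1-1/\sqrt2$. The minimizers of $E^{PN}$ are exactly the square networks
\[
\phi(x)=\big(U^*(x_1+a_1),\,U^*(x_2+a_2)\big),\qquad a_1,a_2\in\R.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:matrix} with $\tau=0$, and by Parseval's identity in the transversal variable,
\[
E^{PN}(\phi)\ge\frac1N\int_0^NF\big(\phi_1(\cdot,x_2)\big)\,dx_2+\frac1N\int_0^NF\big(\phi_2(x_1,\cdot)\big)\,dx_1\ge2F(U^*).
\]
The square networks give equality. Conversely, assume that equality holds. The matrix $K(k)-\kappa\diag(|k_1|,|k_2|)$ is positive definite if $k_1k_2\ne0$. It equals $\kappa(1-\nu)\diag(|k_2|,|k_1|)$ if $k_1k_2=0$. Hence $w_i$ depends only on $x_i$. By Lemma \ref{lem:1d}, for almost every $x_2$ there exists $a(x_2)$ such that
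\[
\e x_1-\omega x_2+w_1(x_1)=U^*(x_1+a(x_2))\qquad\text{for a.e. }x_1.
\]
Comparing means, we find that $\e a(x_2)+\omega x_2$ is constant. If $\omega\ne0$, then almost all the translates of $U^*(t)-\e t$ would agree up to additive constants, and $U^*$ would be affine. Therefore $\omega=0$, and $a$ is constant. The same argument applies to $\phi_2$.
\end{proof}

If $V$ is even, the substitution in Remark \ref{rem:twist} shows that Theorem \ref{thm:PN} holds for twist boundaries whenever $\nu>1-\sqrt2$. This includes all pairs of crystals with equal moduli and nonnegative Poisson ratio.

The next result shows that the bound on $\nu$ in Theorem \ref{thm:PN} cannot be raised above $1/3$. The mechanism is the orientational epitaxy of Novaco and McTague \cite{NM}.

\begin{proposition}\label{prop:NM}
Let $\nu>1/3$, $\e>0$ and $V(t)=-\beta\cos2\pi t$. There exists $N\in\e^{-1}\N$ such that, for all small $\beta>0$, the square networks do not minimize $E^{PN}$.
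\end{proposition}

\begin{proof}
Write $U^*=\e t+f$, where $f$ has period $\e^{-1}$ and zero mean. By Taylor's formula,
\[
\av{V(U^*)}\ge2\pi\beta\av{f\sin2\pi\e t}-2\pi^2\beta\av{f^2}.
\]
The last term is absorbed by Poincar\'e's inequality. Minimizing the resulting quadratic expression, we obtain
\[
2F(U^*)\ge-\frac{\pi\beta^2}{\kappa\e}-O(\beta^3).
\]
Now let $\omega=\e\tan\vartheta$ with $\tan\vartheta$ rational, and choose $N$ such that $N\e$ and $N\omega$ are integers. Set $k^i:=2\pi(\e I+\omega J)^Te_i$ and
\[
w:=-2\pi\beta\sum_{i=1}^2K(k^i)^{-1}e_i\,\sin(k^i\cdot x).
\]
The energy of the corresponding slip is
\[
-\pi^2\beta^2\sum_{i=1}^2e_i\cdot K(k^i)^{-1}e_i+O(\beta^3)=-\frac{\pi\beta^2}{\kappa\e}\cos\vartheta\,\Big(1+\frac\nu{1-\nu}\sin^2\vartheta\Big)+O(\beta^3).
\]
Since $\frac\nu{1-\nu}>\frac12$, we have $\cos\vartheta\,(1+\frac\nu{1-\nu}\sin^2\vartheta)>1$ for small $\vartheta\neq0$. We fix such a $\vartheta$ and take $\beta$ small.
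\end{proof}

\section{Conclusions and perspectives}

\subsection{Main achievements}
We have shown that the straightness of misfit dislocations, their edge character, their equal spacing and the alignment of the two crystals all follow from energy minimization. In the line defect model this holds for all isotropic moduli, above a threshold for the core energy that is uniform in the misfit. In the Peierls--Nabarro model it holds with no additional core energy, for $\nu<1-1/\sqrt2$.

\subsection{Perspectives}
We have not computed the best value of $\gamma_0$ for $\nu>1-1/\sqrt2$. In the Peierls--Nabarro model, the range $1-1/\sqrt2\le\nu\le1/3$ is not covered by either Theorem \ref{thm:PN} or Proposition \ref{prop:NM}. Strongly anisotropic crystals and interfaces with hexagonal symmetry also remain open.

The conjecture of \cite{FPP} is still open in finite elasticity. Estimate \eqref{stab} suggests an approach to its small misfit version. Since $\X$ is of order $\e$ for a network that is uneven on the scale of its spacing, one would need to compare the nonlinear and linearized energies up to errors $o(\e)$ and multiples of $\D$.

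\subsection{Conclusions}
Within linearized isotropic elasticity, and in the ranges of parameters described above, the periodic square network on which the classical theory of semi-coherent interfaces is based is the exact ground state.

\end{document}
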